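# Finite time breakdown of vortex sheets of arbitrary size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that periodic vortex sheets cease to be smooth graphs in finite time. Without mean shear this happens for all nontrivial data, in two and three dimensions. With shear it happens, in two dimensions, for generic data of any size and sign. If the vorticity has one sign, then the slope itself becomes unbounded for such data, however the solution is continued past earlier singularities.

## 1. Introduction

The subject of this paper is the Kelvin–Helmholtz system

$$u=\mp\tfrac U2e_1+\nabla\phi_\pm\quad\text{in }\Omega_\pm=\{\pm(y-\eta(x,t))>0\},\tag{1.1}$$

$$\eta_t=u_+\cdot N=u_-\cdot N,\qquad\big[\phi_t+\tfrac12|u|^2\big]=0\quad\text{on }y=\eta(x,t).\tag{1.2}$$

Here $x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $y\in\mathbb R$, the potentials $\phi_\pm$ are bounded and harmonic, $N=(-\nabla\eta,1)$, and $[f]=f_--f_+$. The constant $U$ is the mean shear. These are the incompressible Euler equations with vorticity concentrated on a graph. For $d=1$ they are the Birkhoff–Rott equation.

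Analytic data give a local solution [18], and some analyticity is necessary [13], [19]. Moore [16] predicted that a sinusoidal perturbation of size $\varepsilon$ of the flat sheet with $U=1$ develops infinite curvature at a time close to $2\log(1/\varepsilon)$. Caflisch and Orellana [5] proved existence nearly up to that time. Special singular solutions close to the flat sheet were constructed in [6] and [11]. Duchon and Robert [11] also found global solutions, so not every sheet breaks down. Whether sheets roll up was asked by Birkhoff and Fisher [4], and Krasny's computations [12] indicate that they do.

These constructions are perturbative. Córdoba, Córdoba and Fontelos [8] replaced the vortex sheet by the model $\theta_t=(H\theta)\theta_x$, and used an integral inequality to obtain blow-up of the slope for a large class of data. Our aim is a theorem of that kind for the vortex sheet itself.

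The closest earlier work is the virial theorem of Alazard and Zuily [2] for water waves and its extension to two fluids by Yang [20]. These give polynomial growth of certain norms for as long as the solution exists. We combine such an identity with the transport of the jump of the potential, and growth becomes breakdown.

In Section 2 we show that for $U=0$, in any dimension, every nontrivial classical solution has a finite lifespan, with an explicit bound. In Section 3 we take $d=1$ and $U\ne0$. We show that a global solution must flatten and must have exactly the energy of the flat sheet, a condition that generic data violate. No smallness, symmetry or sign is assumed.

These two theorems do not say whether the sheet first loses smoothness or first turns over. In Section 4 we therefore consider the weak solutions of Delort [10], whose vorticity has one sign and which continue past any singularity. For generic data we prove that none of them stays on graphs of bounded slope beyond a fixed time. For Moore's data this time is $(2+o(1))\log(1/\varepsilon)$, which is sharp. We deduce a similar statement for Navier–Stokes shear layers with small viscosity. The case $d=2$, $U\neq0$ is left open.

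Section 4 uses the mean winding angle. For point vortices its relation to the Hamiltonian is known (see [3]), and a related monotone angle for smooth flows appears in [1]. The symmetrization over triples of points follows an idea of Melnikov and Verdera [15].

## 2. Blow-up for $U=0$

By a classical solution we mean one for which $\eta$ is $C^2$, the potentials are $C^2$ in $(x,y,t)$ up to the sheet, and $\phi_\pm,\partial_t\phi_\pm$ are bounded on compact time intervals.

We normalize $dx$ to have mass one. Unmarked integrals and the $L^2$ norm $\|\cdot\|$ are taken over $\mathbb T^d\times\mathbb R$. Put $v=\nabla\phi_\pm$ and $\sigma=\mp1$ in $\Omega_\pm$, so that $u=v+\frac U2\sigma e_1$. The field $v$ decays exponentially in $y$. We write $u=(u_h,w)$ with $w$ vertical, $\bar u=(u_++u_-)/2$, and $\xi(x,t)=[\phi]$. For every $U$ the following hold:

- The mean of $\eta$ is constant, and we take it to be zero.
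- The energy $E=\frac12\int(|u|^2-U^2/4)$ is constant.
- The function $\Gamma=Ux_1+\xi$ satisfies $\Gamma_t+\bar u_h\cdot\nabla\Gamma=0$.

The first two are the usual conservation laws. The third follows from (1.2), since $\xi_t=-\bar u\cdot[u]+\eta_t[w]$ and $\nabla\Gamma=[u_h]+[w]\nabla\eta$. Define

$$h(t)=\int_{\mathbb T^d}|\eta|\,dx,\qquad V(t)=\int_{\mathbb T^d}\eta\,\xi\,dx.$$

**Theorem 2.1.** *Let $d\geq1$ and $U=0$. If a classical solution with $u\not\equiv0$ exists on $[0,T]$, and $M=\max\xi(\cdot,0)-\min\xi(\cdot,0)$, then*

$$T\le\max\Big\{\frac{2Mh(0)}E,\ \frac{8M^3}{E^2}\Big\}.$$

*Proof.* Since $\xi=\Gamma$ is transported, its oscillation is always $M$. As $\eta$ has mean zero,

$$|V|\le\tfrac12Mh.\tag{2.1}$$

The next lemma shows that $V$ grows faster than $h$ can.

**Lemma 2.2.** *For every $U$, every $R>0$ and $s<t$,*

$$V'=\tfrac12\|v\|^2+\|w\|^2,\tag{2.2}$$

$$|h(t)-h(s)|\le R+\frac1{\sqrt{2R}}\int_s^t\|v\|\,d\tau.\tag{2.3}$$

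*Proof.* The divergence theorem applied to $\phi_\pm u$ in $\Omega_\pm$ gives

$$\int_{\mathbb T^d}\eta_t\xi\,dx=\int v\cdot u=\|v\|^2+\frac U2\int\sigma v_1.$$

Consider the field $X=y\big(wu-\frac12(|u|^2-U^2/4)e_y\big)$. By (1.2), $[X\cdot N]=\eta\xi_t$. On each side $u$ is irrotational and divergence free, so $\operatorname{div}X=w^2-\frac12(|u|^2-U^2/4)$. Hence

$$\int_{\mathbb T^d}\eta\xi_t\,dx=\|w\|^2-\frac12\|v\|^2-\frac U2\int\sigma v_1.$$

The sum of these two identities is (2.2).

For $F(y)=\sqrt{R^2+y^2}$, the divergence theorem applied to $F'(y)u$ gives

$$\frac d{dt}\int_{\mathbb T^d}F(\eta)\,dx=\frac12\int\sigma F''w.$$

Since $0\le F''\le1/R$ and $\int F''dy=2$, we have $\|F''\|^2\le2/R$. Together with $|y|\le F\le|y|+R$, this gives (2.3). ∎

When $U=0$ we have $\|v\|^2=2E$. Taking $R=(ET^2)^{1/3}$ in (2.3), we get $h(T)\le h(0)+2(ET^2)^{1/3}$. By (2.1) and (2.2),

$$ET\le V(T)-V(0)\le Mh(0)+M(ET^2)^{1/3}.$$

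One of the last two terms is at least $ET/2$, and Theorem 2.1 follows. ∎

## 3. The effect of shear

With shear the energy has no sign and no longer controls $\|v\|$. On the other hand, a corrugated sheet must deflect the two streams, and this makes the growth of $V$ exponential.

**Theorem 3.1.** *Let $d=1$ and $U\ne0$. If a classical solution exists for all $t\geq0$, then*

$$E=0,\qquad\int_0^\infty\|v\|^2dt<\infty,\qquad h(t)\to0,$$

*and either $V(0)<0$ or the solution is the flat sheet $\eta=0$, $v=0$. In particular, every datum with $E\ne0$, and every datum other than the flat sheet with $V(0)\geq0$, has a finite lifespan.*

*Proof.* In one dimension, transport preserves the total variation of $\Gamma$ over a period. So the oscillation of $\xi=\Gamma-Ux$ is at most a constant $M$ determined by the datum, and $|V|\le Mh$.

**Lemma 3.2.** *With $q(s)=s-1+e^{-s}$, one has $\|v\|^2\geq\frac12U^2q(h)$.*

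*Proof.* Let $\tilde\sigma$ be $\sigma$ minus its mean in $x$. Let $\kappa(y)=\frac12e^{-|y|}$, and put

$$Q=\int\tilde\sigma\,(\kappa*_y\tilde\sigma),\qquad f=\partial_x^{-1}(\kappa*_y\tilde\sigma).$$

Since $\hat\kappa(k)=(1+k^2)^{-1}$, Plancherel's theorem gives $\|\nabla f\|^2\le Q$. The field $u$ is divergence free across the sheet, so $\int v\cdot\nabla f=-\frac U2\int\sigma f_x=-\frac U2Q$. Thus $\|v\|^2\geq U^2Q/4$.

The function $\sigma(x,\cdot)-\sigma(x',\cdot)$ is $\pm2$ times the indicator of an interval of length $|\eta(x)-\eta(x')|$. Therefore

$$Q=2\iint q(|\eta(x)-\eta(x')|)\,dx\,dx'\geq2q(h)$$

by Jensen's inequality. ∎

From (2.2) and (2.3) with $R=1$,

$$h(t)\le h(0)+1+\sqrt{tM(h(t)+h(0))}.$$

Hence $h$ and $V$ grow at most linearly. Lemma 3.2 gives $V'\geq\frac14U^2q(|V|/M)$, and $q(s)/s$ is increasing. If $V$ were ever positive it would therefore grow exponentially. We conclude that $V\le0$ always, and

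$$\int_0^\infty\|v\|^2dt\le2|V(0)|.\tag{3.1}$$

If $V(0)=0$, then $v=0$ and $h=0$. In general $q(h)$ is integrable in time, and $h$ is uniformly continuous by (2.3) and (3.1). So $h\to0$.

It remains to show that $E=\frac12\|v\|^2+\frac U2\int\sigma v_1$ vanishes. Take $R>\max|\eta(\cdot,0)|$. Let $\theta(y)$ be $0$ for $|y|\le R$, equal to $-\operatorname{sgn}y$ for $|y|\geq2R$, and linear in between. The equations

$$\partial_tu_1+\operatorname{div}(u_1u)+p_x=0,\qquad\sigma_t+\operatorname{div}(\sigma u)=0$$

hold across the sheet, with a periodic pressure $p$. They give $\frac d{dt}\int\theta v_1=\int\theta'v_1w$. At $t=0$ we have $\int\theta v_1=0$, since $v_1=\partial_x\phi_\pm$ on each horizontal line where $\theta\neq0$. Also $\|\sigma-\theta\|^2\le C(h+R)$. By (3.1),

$$\Big|\int\sigma v_1\Big|\le C(h+R)^{1/2}\|v\|+\frac{2|V(0)|}R.$$

Let $t\to\infty$ along a sequence on which $\|v\|\to0$, and then let $R\to\infty$. This gives $E=0$. ∎

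*Remark 3.3.* For fixed $\eta$, the energy is a quadratic polynomial in $\xi$ whose leading part is positive modulo constants. So $E\ne0$ is an open and dense condition. Time reversal changes the sign of $V$, so the flat sheet is the only classical solution defined for all $t\in\mathbb R$.

## 4. Weak solutions of one sign

Let $d=1$ and $U=1$, and let the vorticity be $2\pi\mu_t$, where $\mu_t$ is a probability measure on $\mathbb T\times\mathbb R$. We write $z=x+iy$, and $|x|$, $|z|$ denote distances to the origin in the circle and the cylinder. Set

$$G=\tfrac12\log(2\cosh y-2\cos x),\qquad\vartheta=\arctan\big(\cot\tfrac x2\tanh\tfrac y2\big),\qquad K=\frac{(-\sinh y,\ \sin x)}{2(\cosh y-\cos x)}.$$

For $0<x<2\pi$ we have $G+i\vartheta=\log(2\sin\frac z2)$ and $K=\nabla^\perp G=\nabla\vartheta$.

From now on unmarked integrals are taken with respect to $\mu_t$ in each variable, and $\Delta f$ means $f(z)-f(z')$. The energy and the mean winding angle are

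$$E=-\frac12\iint G(\Delta z),\qquad\Phi=\iint\vartheta(\Delta z).$$

As in [10] and [17], a *weak solution* is a weakly continuous family of probability measures without atoms such that

$$\frac d{dt}\int f=\frac12\iint K(\Delta z)\cdot\Delta(\nabla f)\qquad\text{for all }f\in C_c^\infty.\tag{4.1}$$

It has *slope at most $L$* on $[0,T]$ if each $\mu_t$ is supported in the graph of an $L$-Lipschitz function. The supports then lie in a fixed compact set, and $|\Phi|\le\pi/2$.

### 4.1. Integrability of the strength

The definition allows $\mu_t$ to be singular with respect to arc length. The known criterion for a weak solution to satisfy the Birkhoff–Rott equation requires a square integrable strength [14]. We show that on graphs such integrability is automatic.

**Theorem 4.1.** *Let $\mu_t$ be a weak solution with slope at most $L$ on $[0,T]$. Then its projection on the $x$ axis has a density $\rho\in L^3(\mathbb T\times(0,T))$, and $u=\mathrm{p.v.}\,K*\mu_t$ exists in $L^2(d\mu_t\,dt)$. The energy is finite and constant, and $\Phi$ is absolutely continuous, with*

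$$\Phi'=2I,\qquad I=\int|u|^2.\tag{4.2}$$

*Proof.* In this proof constants may depend on $L$ and $T$. Let $F$ be smooth and even. Approximating $F(z-z')$ in $C^2$ by sums of products, we obtain from (4.1)

$$\frac d{dt}\iint F(\Delta z)=\frac13\iiint k[F],\tag{4.3}$$

where, with $z_{ij}=z_i-z_j$,

$$k[F]=\sum_{\rm cyc}K(z_{12})\cdot\big(\nabla F(z_{13})-\nabla F(z_{23})\big)=\sum_{\rm cyc}\nabla F(z_{12})\cdot\big(K(z_{13})-K(z_{23})\big).$$

Let $k_0[F]$ be the same expression with the planar kernel $i/\bar z$ in place of $K$. Let $\ell$ be the diameter of the triple, and put

$$\|F\|_r=\sup_{0<|z|\le r}\big(|z||\nabla F|+|z|^2|\nabla^2F|\big).$$

If $F$ is even, supported in the unit disc and smooth off the origin, then

$$|k_0[F]|\le C\ell^{-2}\|F\|_\ell,\qquad\big|k[F]-k_0[F]\mathbf 1_{\ell\le1/2}\big|\le C\|F\|_1.\tag{4.4}$$

To see this, let $z_{12}$ be the shortest side and write

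$$\begin{aligned}k[F]={}&K(z_{12})\cdot(\nabla F(z_{13})-\nabla F(z_{23}))+\nabla F(z_{12})\cdot(K(z_{13})-K(z_{23}))\\&+\nabla F(z_{13})\cdot K(z_{23})+\nabla F(z_{23})\cdot K(z_{13}).\end{aligned}$$

When $|z_{12}|<\ell/4$, apply the mean value theorem to the two differences. Otherwise bound each term directly. For the comparison with $k_0$, use that $K-i/\bar z$ is smooth near $0$.

The proof rests on the following inequality for triangles.

**Lemma 4.2.** *Let $F_p=|z|^p\arctan(y/x)$ with $0<p\le2$. For any three points of the plane with distinct abscissas,*

$$k_0[F_p]\geq\frac p{40}\,\ell^{p-2}.$$

*Proof.* To the side $\zeta=z_{12}$ associate $\dot\zeta=i/\bar z_{13}-i/\bar z_{23}$ and its inclination $\varphi\in(-\pi/2,\pi/2)$. Then

$$k_0[F_p]=\sum_{\rm sides}|\zeta|^p\big(\operatorname{Im}(\dot\zeta/\zeta)+p\varphi\operatorname{Re}(\dot\zeta/\zeta)\big).$$

This is homogeneous of degree $p-2$ and invariant under $y\mapsto-y$. We may therefore take the vertices to be $e^{i\varphi_0}\{0,1,be^{iA}\}$, where

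$$1-be^{iA}=ae^{-iB},\qquad a,b\le1,\qquad0\le A,B<\pi/2,\qquad|\varphi_0|<\pi/2.$$

Put $s=\sin(A+B)$. The law of sines gives $\sin A=as$, $\sin B=bs$ and $a\cos A+b\cos B=\cos(A-B)$. Using these, the values of $\dot\zeta/\zeta$ on the sides of lengths $1$, $a$, $b$ are respectively

$$\frac{s(b^2-a^2)}{ab}+i\Big(\frac{\cos A}b+\frac{\cos B}a\Big),\qquad\frac{s(1-b^2)}{ab}+i\Big(2s^2-\frac{\cos A}b\Big),\qquad-\frac{s(1-a^2)}{ab}+i\Big(2s^2-\frac{\cos B}a\Big).$$

The inclination of side $a$ is at least $\varphi_0-B$, and that of side $b$ is at most $\varphi_0+A$. Hence $k_0[F_p]\geq S_p+p\varphi_0Z$, where

$$S_p=\sum\Big(a^p(2s^2-pm_a)+(1-a^p)\frac{\cos A}b\Big),\qquad m_a=\frac{Bs(1-b^2)}{ab},$$

$$Z=\frac s{ab}\big((a^p-a^2)(1-b^2)-(b^p-b^2)(1-a^2)\big).$$

Here $\sum$ adds the term obtained by exchanging $(a,A)$ with $(b,B)$.

Since $0\le a^p-a^2\le(1-\frac p2)(1-a^2)$, we have $|Z|\le(1-\frac p2)J$ with $J=s(1-a^2)(1-b^2)/(ab)$. If $s>0$, then

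$$J=\frac{\sin(2A+B)\sin(A+2B)}s\le\frac{\sin^2\frac32(A+B)}s.$$

As $A+B\le2\pi/3$, we have $\sin\frac32(A+B)\le\frac32s$. Treating $s\le\frac23$ and $s\geq\frac23$ separately, we obtain

$$J\le\min\{9s/4,\ 1/s\}\le2-s^2,\qquad k_0[F_p]\geq S_p-\tfrac\pi4p(2-p)J.\tag{4.5}$$

Next let $\alpha=a\cos B$. From $B\le\tan B=abs/\alpha$ and $1-b^2=2\alpha-a^2$ we get

$$m_a\le s^2(2-a^2/\alpha)\le s^2\min\{2,\ \alpha/a^2\}.$$

In particular $\sum a^2m_a\le s^2$, because $a\cos B+b\cos A=1$.

Suppose that $p=2-q$ with $0\le q\le1$. The law of cosines gives $\sum\big(2a^2s^2+(1-a^2)\frac{\cos A}b\big)=3$. Therefore

$$S_p=3-p\sum a^2m_a+\sum(a^p-a^2)\Big(2s^2-pm_a-\frac{\cos A}b\Big).$$

We have $0\le a^p-a^2\le qa(1-a)$, $\;2s^2-pm_a\geq-2(1-q)s^2$ and $1-a\le b$. So

$$S_p\geq3-ps^2-q(1-q)s^2-q\sum a\cos A\geq3-q-(2-q^2)s^2.\tag{4.6}$$

Insert this and $J\le2-s^2$ in (4.5). The resulting bound is smallest at $s=1$, whence

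$$k_0[F_p]\geq1-q+q^2-\tfrac45q(2-q)>\tfrac1{20}.$$

Suppose finally that $p\le1$. Then $2s^2-pm_a\geq0$, $a^p\geq a$ and $1-a^p\geq p(1-a)$. With $a+b\geq1$ these give $S_p\geq2(1-p)s^2+pS_1$, and $S_1\geq2-s^2$ by (4.6). Write $2-p=1+(1-p)$ in (4.5) and use both bounds for $J$:

$$k_0[F_p]\geq p\big(1-\tfrac\pi4\big)(2-s^2)+(1-p)(2s^2-2ps)\geq\frac p5-\frac{(1-p)p^2}2\geq\frac{3p}{40}.\qquad∎$$

We return to the theorem. On the support of $\mu_t\otimes\mu_t$ we have $|\Delta y|\le L|\Delta x|$. Outside a larger cone we may thus modify $\arctan(y/x)$ so that it is smooth off the origin, even and homogeneous of degree zero. Let $\chi$ be a smooth radial nonincreasing cutoff, equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\geq1$, and let $\chi_r=\chi(\cdot/r)$. Put

$$N_p=\int_0^T\!\!\iiint\ell^{p-2}\,dt.$$

Clearly $N_2<\infty$. Suppose $N_p<\infty$, and consider

$$F=\chi F_p\,(|z|+r)^{-\epsilon},\qquad0\le\epsilon\le p/2,\quad0<r<1.$$

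Identity (4.3) holds for $(1-\chi_\tau)F$. Since $\|\chi_\tau F\|_\ell\le C_r\min\{\ell,\tau\}^p$, estimate (4.4) and dominated convergence show that it holds for $F$ as well.

Fix a triple with $\ell\le\frac12$. On $|z|\le\ell$ write

$$F=(\ell+r)^{-\epsilon}(F_p+\psi F_p),\qquad\psi=\Big(\frac{\ell+r}{|z|+r}\Big)^\epsilon-1.$$

At $|z|=\tau\ell$ we have $|\psi|+|z||\nabla\psi|+|z|^2|\nabla^2\psi|\le C\epsilon\tau^{-\epsilon}(1+\log\frac1\tau)$. Therefore $\|\psi F_p\|_\ell\le C\epsilon\ell^p/p$. By Lemma 4.2 and (4.4),

$$k_0[F]\geq\Big(\frac p{40}-\frac{C\epsilon}p\Big)\ell^{p-2}(\ell+r)^{-\epsilon}.$$

Both $\sup|F|$ and $\|F\|_1$ are bounded independently of $p,\epsilon,r$. Take $\epsilon=cp^2$ with $c$ small, integrate (4.3) in time and let $r\to0$. This gives $N_{p-cp^2}<\infty$. By iteration every $N_p$ is finite, and the choice $\epsilon=0$ then gives

$$pN_p\le C\qquad(0<p\le2).$$

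Let $n(r)=r^{-2}\int_0^T\mu_t^{\otimes3}\{\ell\le r\}\,dt$. For $p\le1$ the last bound implies $p\int_0^1r^{p-1}n(r)\,dr\le C$. Letting $p\to0$, we find $\liminf_{r\to0}n(r)\le C$. Now average the projection of $\mu_t$ over equal arcs of length comparable to, and at most, $r/(1+L)$. The resulting density satisfies $\iint\rho_r^3\,dx\,dt\le Cn(r)$. Hence $\rho\in L^3$.

On a Lipschitz graph, the maximal truncated Cauchy integral is bounded on $L^3$, with norm depending only on $L$, and principal values exist almost everywhere [7], [9]. Thus $u$ exists and $I\le C\|\rho(t)\|_{L^3}^3$. For almost every $t$ and every Lipschitz field $X$,

$$\int u\cdot X=\frac12\iint K(\Delta z)\cdot\Delta X.\tag{4.7}$$

Finally let $W=G+i\vartheta$ and $W_r=(1-\chi_r)W+\chi_r\log r$. This function is smooth near $\{|y|\le L|x|\}$, so

$$\frac d{dt}\iint W_r(\Delta z)=2\int u\cdot(\nabla W_r*\mu_t),\qquad\nabla W_r=(1-\chi_r)\nabla W-(W-\log r)\nabla\chi_r.$$

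The first part of $\nabla W_r$ gives an average of truncated singular integrals. The second part is odd, is supported in $|z|\le r$, and has size $O(r^{-1})$ and gradient $O(r^{-2})$. Its convolution with $\mu_t$ is dominated by the maximal function of $\rho$, and tends to zero at each Lebesgue point of $\rho$ where the graph has a tangent. Since $\mathrm{p.v.}\,\nabla G*\mu_t$ is orthogonal to $u$, the right side of the identity tends to $2iI$ in $L^1(0,T)$.

For every $t$ we have $\iint W_r\to-2E+i\Phi$, because $\operatorname{Re}W_r=\max\{G,\log r\}+O(\mathbf 1_{|z|\le2r})$ and $\mu_t$ has no atoms. The energy is finite whenever $\rho(t)\in L^3$. It is therefore finite and constant, and (4.2) holds. This completes the proof of Theorem 4.1. ∎

### 4.2. Blow-up of the slope

**Theorem 4.3.** *Let $\mu_t$ be a weak solution with slope at most $L$ on $[0,T]$.*

1. *If $E(\mu_0)\ne0$, then $T\le T_*$, where $T_*<\infty$ depends only on $\mu_0$.*
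2. *If $\Phi(\mu_0)\geq0$ and $S=\iint\tanh^2(\Delta y)$, then for every $\lambda>1$,*
$$T\le\lambda\log\frac1{\Phi(\mu_0)+S(\mu_0)}+C_\lambda.$$

*Neither bound depends on $L$.*

*Proof.* In view of (4.2) and $|\Phi|\le\pi/2$, we need lower bounds for $I$ that do not involve the slope.

**Lemma 4.4.** *Consider probability measures with $L^3$ density on a Lipschitz graph. They satisfy*

$$\iint\min\{1,(\Delta y)^2\}\le CI\tag{4.8}$$

*with an absolute constant. Along any sequence of such measures with $I\to0$:*

(a) *$E\to0$, provided that $\iint(\Delta y)^2$ is bounded;*

(b) *$|\Phi|\le(2+o(1))I$.*

*Proof.* Write $\epsilon=\sqrt I$ and $D=\cosh\Delta y-\cos\Delta x$. Formula (4.7) reads

$$\iint\Delta f\,\frac{\sinh\Delta y}D=-4\int fu_1,\qquad\iint\Delta f\,\frac{\sin\Delta x}D=4\int fu_2.\tag{4.9}$$

Translate so that $0$ is a median of $y$. For $0<\delta\le1$ put

$$Y=\max\{-\delta,\min\{y,\delta\}\},\qquad e=\frac{\Delta Y\sinh\Delta y}D,\qquad m=\mu\{|y|>\delta\}.$$

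Then $e\geq\Delta Y\tanh(\Delta y/2)\geq c(\Delta Y)^2$, and $\iint(\Delta Y)^2\geq\frac12\int Y^2$ by the choice of origin. Taking $f=Y$ in the first identity of (4.9) gives

$$\int Y^2+\iint e\le C\epsilon^2,\qquad m\le C\epsilon^2/\delta^2.\tag{4.10}$$

The case $\delta=1$ proves (4.8).

*Proof of* (a). For $r\le\frac12$, use (4.7) with $X=\nabla^\perp f$ and $f=\chi(z-z_0)\sqrt{r^2+|z-z_0|^2}$. This field is bounded. The Hessian of $f$ is at least $-C$ everywhere and at least $1/(3r)$ on $B_r(z_0)$. Thus $K\cdot\Delta X\geq-C$ for all pairs, and $K\cdot\Delta X\geq1/(3r)-C$ for pairs in the ball. It follows that

$$\mu(B_r(z_0))^2\le Cr(1+\epsilon).\tag{4.11}$$

By (4.10) and (4.11) the sequence is tight, and every limit is a measure without atoms on $\{y=0\}$. Let $c_k$ be the integral of $e^{ikx}$ against such a limit. Passing to the limit in the second identity of (4.9) with $f=e^{ikx}$, we get

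$$c_k+\sum_{0<j<k}c_jc_{k-j}=0\qquad(k\geq1).$$

So all these $c_k$ vanish, and the sequence converges to the flat sheet, whose energy is zero. The function $G(\Delta z)$ is uniformly integrable, near the diagonal by (4.11) and at infinity by the assumed moment bound. This proves (a).

*Proof of* (b). The convergence just proved did not use the moment bound. Applied to a constant sequence, it shows that $I=0$ only for the flat sheet. We may thus assume $\epsilon>0$, and we may pass to subsequences. By (4.9),

$$\Phi=2\int Yu_2+\iint R,\qquad R=\vartheta(\Delta z)-\frac{\Delta Y\sin\Delta x}{2D}.\tag{4.12}$$

The kernel $R$ is bounded, symmetric, odd in $\Delta x$, and continuous where $\Delta x\ne0$, including at $y=\pm\infty$. Since the measures converge to the flat sheet, for each fixed $\delta$ we have

$$\omega(\delta)=\sup_{|y|>\delta}\Big|\int R(z,z')\,d\mu(z')\Big|\to0.$$

Let $\delta\to0$ along the sequence so slowly that $\omega(\delta)+\epsilon=o(\delta^2)$. Call a pair *low* if $|y|,|y'|\le\delta$. The other pairs contribute at most $2m\omega(\delta)+Cm^2=o(\epsilon^2)$ to $|\iint R|$.

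For a low pair put $\tau=\tanh(\Delta y/2)$. Then

$$R=\vartheta-(1+O(\tau^2))\sin\vartheta\cos\vartheta,\qquad e\geq2\max\{\sin^2\vartheta,\tau^2\},$$

so $|R|\le C|\vartheta|e$. If also $|\Delta x|>r$, then $|\vartheta|\le C\delta/r$. For each fixed $r>0$ we conclude that

$$\Big|\iint R\Big|\le C\iint_{|\Delta x|\le r}e+o(\epsilon^2).\tag{4.13}$$

By (4.10) and the Cauchy–Schwarz inequality, we may assume that the projections of $Y\mu/\epsilon$ and $u_j\mu/\epsilon$ converge weakly to $g\,dx$ and $g_j\,dx$. These functions belong to $L^2(\mathbb T)$. They satisfy $\|g_1\|^2+\|g_2\|^2\le1$, and $g_2$ has mean zero by (4.9).

If $|\Delta x|\le r\le1$ and $\delta\le r^2$, then $e\geq c(\Delta Y)^2/r^2$. Indeed, $D\le Cr^2$ when $|\Delta y|\le r$, and $|\sinh\Delta y|/D\geq\frac12$ otherwise. Divide $\mathbb T$ into equal arcs of length $r$, and let $P_rY$ be the $\mu$-average of $Y$ above each arc. Each arc eventually carries mass comparable to $r$, so

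$$\int|Y-P_rY|^2\le Cr\epsilon^2.$$

The step function $P_rY/\epsilon$ converges to the corresponding average of $g$. Since the arcs may be arbitrarily short, we obtain

$$\frac1{\epsilon^2}\int Yu_j\to\langle g,g_j\rangle,\qquad\frac1{\epsilon^2}\iint_{|\Delta x|>r}\frac{(\Delta Y)^2}{1-\cos\Delta x}\to\iint_{|\Delta x|>r}\frac{(\Delta g)^2\,dx\,dx'}{1-\cos\Delta x}.\tag{4.14}$$

Now divide the first identity of (4.9) by $\epsilon$, with $f=f(x)$ smooth. Pairs that are not low contribute $O(m/\epsilon)=o(1)$. Low pairs with $|\Delta x|\le r$ contribute $O(\sqrt r)$, because there $|\Delta f\sinh\Delta y|/D\le C\sqrt e$. On the remaining pairs, $\sinh\Delta y/D=(1+o(1))\Delta Y/(1-\cos\Delta x)$. Passing to the limit and then letting $r\to0$, we find

$$\Lambda g=-2g_1,\qquad\Lambda=|\partial_x|.$$

By (4.9) and (4.14), it follows that

$$\frac1{\epsilon^2}\iint e\to2\langle g,\Lambda g\rangle=\iint\frac{(\Delta g)^2\,dx\,dx'}{1-\cos\Delta x}.$$

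For every pair with $|\Delta x|>r$ we have $e\geq(1-o(1))(\Delta Y)^2/(1-\cos\Delta x)$. This is immediate if $|\Delta y|\le\sqrt\delta$. Otherwise it follows from $e\geq|\Delta Y|\tanh(\sqrt\delta/2)$ and $|\Delta Y|\le2\delta$. Subtracting the second limit in (4.14),

$$\limsup\frac1{\epsilon^2}\iint_{|\Delta x|\le r}e\le\iint_{|\Delta x|\le r}\frac{(\Delta g)^2\,dx\,dx'}{1-\cos\Delta x},$$

and the right side tends to zero with $r$. From (4.12)–(4.14) we get $\Phi/I\to2\langle g,g_2\rangle$. Since $g_2$ has mean zero,

$$2|\langle g,g_2\rangle|\le2\|\Lambda g\|\|g_2\|=4\|g_1\|\|g_2\|\le2.\qquad∎$$

We can now finish the proof of the theorem. By (4.2), $\int_0^TI\,dt\le\pi/2$.

Let $F(y)$ be smooth and even, zero for $|y|\le1$ and equal to $y^2$ for $|y|\geq2$. Since $yK_2$ is bounded, so is $k[F]$. Moreover $k[F]$ vanishes unless two of the three heights differ by more than $1$. By (4.3) and (4.8), $\frac d{dt}\iint F(\Delta y)\le CI$. Thus $\iint(\Delta y)^2$ is bounded in terms of $\mu_0$ alone. If $E\ne0$, Lemma 4.4(a) gives $I\geq c(\mu_0)>0$ for almost every $t$. This proves part 1.

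For part 2, Lemma 4.4(b) gives

$$\Phi'\geq\min\{|\Phi|/\lambda,\ c_\lambda\}.\tag{4.15}$$

By (4.8) we have $S\le CI$ and $|S'|\le C\sqrt{SI}\le CI$. If $T\geq1$, it follows that $S(\mu_0)\le C\int_0^1I\,dt$, and so $\Phi(\mu_1)\geq\Phi(\mu_0)+cS(\mu_0)$. Integrating (4.15) from $t=1$ and using $\Phi\le\pi/2$, we obtain part 2. ∎

*Remark 4.5.* Moore's datum is the curve $y=\varepsilon\sin x$ with circulation uniform in $x$. Here $\Phi=0$ by symmetry and $S\sim\varepsilon^2$. So no weak solution keeps a bounded slope beyond the time $(2+o(1))\log(1/\varepsilon)$. A nearly flat analytic solution exists up to the time $(2-o(1))\log(1/\varepsilon)$ by [5], so the constant $2$ cannot be lowered.

### 4.3. Small viscosity

Since Theorem 4.3 assumes nothing about the strength of the sheet, it can be applied to limits of smooth flows.

**Theorem 4.6.** *Let $\mu_0$ be a probability measure on a Lipschitz graph, with finite nonzero energy. Let $T>T_*$, and let $L,B>0$. There is $\delta>0$ with the following property.*

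*Let $2\pi\mu^\nu_t$, with $\mu^\nu_t$ a smooth rapidly decaying probability density, be the vorticity of a Navier–Stokes or Euler flow with viscosity $0\le\nu\le\delta$. Suppose that $\mu_0^\nu$ is within $\delta$ of $\mu_0$ in the Prokhorov metric, and that $E(\mu_0^\nu)+\int y^2d\mu_0^\nu\le B$. Then there is a time $t\le T$ at which*

$$\mu_t^\nu\{z:\operatorname{dist}(z,\Sigma)>\delta\}\geq\delta\qquad\text{for every }L\text{-Lipschitz graph }\Sigma.$$

*Proof.* Suppose the statement fails for a sequence $\delta\to0$. Along each flow the energy does not increase, and $\frac d{dt}\int y^2=\iint\Delta y\,K_2(\Delta z)+2\nu\le C$. Hence, uniformly on $[0,T]$, the measures are tight and

$$\iint\log^+\frac1{|\Delta z|}\le C.$$

They satisfy (4.1) up to an error $O(\nu)$, so they are equicontinuous in time. A subsequence converges weakly for each $t$, and the limits have no atoms. The kernel in (4.1) is bounded and continuous off the diagonal. So, as in [10] and [17], the limit is a weak solution with datum $\mu_0$.

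By assumption, for each $t$ all but $\delta$ of the mass lies within $\delta$ of some $L$-Lipschitz graph. By tightness these graphs have a uniformly convergent subsequence, and its limit supports the limiting measure. The limiting solution therefore has slope at most $L$ on $[0,T]$, contrary to Theorem 4.3. ∎

## References

[1] T. Alazard and A. R. Said, Generic small-scale creation in the two-dimensional Euler equation, arXiv:2603.13079.

[2] T. Alazard and C. Zuily, Virial theorems and equipartition of energy for water waves, preprint, 2023.

[3] M. A. Berger, Hamiltonian dynamics generated by Vassiliev invariants, *J. Phys. A* **34** (2001), 1363–1374.

[4] G. Birkhoff and J. Fisher, Do vortex sheets roll up?, *Rend. Circ. Mat. Palermo* **8** (1959), 77–90.

[5] R. E. Caflisch and O. F. Orellana, Long time existence for a slightly perturbed vortex sheet, *Comm. Pure Appl. Math.* **39** (1986), 807–838.

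[6] R. E. Caflisch and O. F. Orellana, Singular solutions and ill-posedness for the evolution of vortex sheets, *SIAM J. Math. Anal.* **20** (1989), 293–307.

[7] R. R. Coifman, A. McIntosh, and Y. Meyer, L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes, *Ann. of Math.* **116** (1982), 361–387.

[8] A. Córdoba, D. Córdoba, and M. A. Fontelos, Formation of singularities for a transport equation with nonlocal velocity, *Ann. of Math.* **162** (2005), 1377–1389.

[9] G. David, Opérateurs intégraux singuliers sur certaines courbes du plan complexe, *Ann. Sci. École Norm. Sup.* **17** (1984), 157–189.

[10] J.-M. Delort, Existence de nappes de tourbillon en dimension deux, *J. Amer. Math. Soc.* **4** (1991), 553–586.

[11] J. Duchon and R. Robert, Global vortex sheet solutions of Euler equations in the plane, *J. Differential Equations* **73** (1988), 215–224.

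[12] R. Krasny, Desingularization of periodic vortex sheet roll-up, *J. Comput. Phys.* **65** (1986), 292–313.

[13] G. Lebeau, Régularité du problème de Kelvin–Helmholtz pour l'équation d'Euler 2d, *ESAIM Control Optim. Calc. Var.* **8** (2002), 801–825.

[14] M. C. Lopes Filho, H. J. Nussenzveig Lopes, and S. Schochet, A criterion for the equivalence of the Birkhoff–Rott and Euler descriptions of vortex sheet evolution, *Trans. Amer. Math. Soc.* **359** (2007), 4125–4142.

[15] M. S. Melnikov and J. Verdera, A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs, *Internat. Math. Res. Notices* (1995), 325–331.

[16] D. W. Moore, The spontaneous appearance of a singularity in the shape of an evolving vortex sheet, *Proc. R. Soc. London A* **365** (1979), 105–119.

[17] S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, *Comm. Partial Differential Equations* **20** (1995), 1077–1104.

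[18] C. Sulem, P.-L. Sulem, C. Bardos, and U. Frisch, Finite time analyticity for the two and three dimensional Kelvin–Helmholtz instability, *Comm. Math. Phys.* **80** (1981), 485–516.

[19] S. Wu, Mathematical analysis of vortex sheets, *Comm. Pure Appl. Math.* **59** (2006), 1065–1206.

[20] H. Yang, Virial theorem and its applications in instability of two-phase water-wave, arXiv:2405.06517.
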